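\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}

\newcommand{\V}{\mathcal{V}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\oM}{\overline{\mathcal{M}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ua}{\underline{a}}
\newcommand{\SO}{\mathrm{SO}(3)}
\newcommand{\ddb}{\partial\overline{\partial}}
\newcommand{\VR}{\mathrm{Vol}_R}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bw}{\mathbf{w}}

\title{Hodge structures on conformal blocks and hyperbolic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

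\begin{abstract}
We study the period maps of $\SO$ conformal blocks at the root of unity of the Chen--Yang volume conjecture. For every odd level $r\geq 5$ and genus $g\geq 2$, we show that the top Hodge bundle is a line, spanned by the primary vector of the $(2,r)$ Virasoro minimal model. It follows that the partition functions of these models never vanish, and that the period metric on a Riemann surface is bounded by the hyperbolic metric, with an explicit area deficit. We then prove a volume conjecture for quasi-Fuchsian manifolds near the Fuchsian locus, in every genus: the pairing of two top Hodge lines grows at the rate of the renormalized volume, and curve operators converge to holonomy traces. In particular, the rescaled period metrics converge to the Weil--Petersson metric.
\end{abstract}

\maketitle

\section{Introduction}

Godfard proved that the conformal blocks of any modular functor carry Hodge structures, and proposed the study of their period maps \cite{God}. The motivation is a question of Deroin and March\'e \cite{DM}: which geometric structures do quantum representations put on moduli spaces of curves? They found five cases, all at level $5$, in which one obtains a complex hyperbolic structure. In general the period domain is much larger than the moduli space.

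In this article we describe the geometry seen by these period maps, in every genus $g\geq2$, for one sequence of modular functors. The result is hyperbolic geometry in dimensions $2$ and $3$.

\subsection{The top Hodge bundle}

Let $r\geq 5$ be odd and let $\V$ be the $\SO$ modular functor at the root $q=A^2=e^{2i\pi/r}$. It is not unitary. This is the root at which Chen and Yang \cite{CY} conjecture that the invariant of a closed hyperbolic $3$-manifold satisfies
\begin{equation}\label{eqCY}
 |\mathrm{RT}_r(M)|^2=\exp\Big(\frac{r}{2\pi}\mathrm{Vol}(M)+o(r)\Big).
\end{equation}

The functor $\V$ is also given by the coinvariants of the $(2,r)$ Virasoro minimal model, which for $r=5$ is the Lee--Yang model. This second description singles out a holomorphic vector $\Omega$ in each flat bundle $\V_g(\ua)$, namely the class of the product of lowest weight vectors. We call it the \emph{primary vector}. The Hodge structure depends only on the monodromy and the gluing maps. Our first result is that it nevertheless determines $\Omega$ up to a scalar function.

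\begin{theorem*}[Top Hodge bundle, (\ref{thmtop})]
Let $g\geq 2$. For all colors $\ua$, the top Hodge bundle of $\V_g(\ua)$ has rank $1$, and $\Omega$ spans it at every point of $\M_{g,n}$.
\end{theorem*}

The correlation functions of the minimal model are the numbers $\langle\Omega,\Omega\rangle$, where $\langle\cdot,\cdot\rangle$ is the flat Hermitian form of the modular functor. This form is indefinite.

\begin{corollary*}[\ref{cornonvanishing}]
In genus $g\geq2$, the partition function and the correlation functions of primary fields of the $(2,r)$ minimal model vanish nowhere.
\end{corollary*}

\subsection{Uniformization}

The colors are $0,1,\dotsc,m$, where $r=2m+3$. Fix a curve $C$ with marked points of colors $a_1,\dotsc,a_n\geq1$, and let one more point $z$, of color $1$, move on $C$. The curvature of the top Hodge bundle gives a pseudo-metric on $C$, the \emph{period metric}
\[
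 ds_r^2=-4\,\partial_z\partial_{\bar z}\log|\langle\Omega,\Omega\rangle|\;|dz|^2 .
\]
Let $ds^2_{\mathrm{hyp}}$ be the conformal metric of curvature $-1$ with cone angles $2\pi\big(1-\frac{2a_i+2}{r}\big)$. For $n=0$ this is the Poincar\'e metric.

\begin{theorem*}[Uniformization, (\ref{thmunif})]
For every $r$ and every marked curve of genus $g\geq2$,
\[
 ds_r^2\leq ds^2_{\mathrm{hyp}}\quad\text{and}\quad
 \mathrm{Area}(ds^2_{\mathrm{hyp}})-\mathrm{Area}(ds_r^2)=\frac{4\pi(3g-3+n)}{r}.
\]
\end{theorem*}

\subsection{Quasi-Fuchsian manifolds}

Let $\T$ be the Teichm\"uller space of a closed surface $S_g$ with $g\geq 2$. For each $X\in\T$, the top Hodge bundle gives a line $\C\Omega_X$ in the fixed vector space $\V(S_g)$. A pair $(X,Y)$ defines a quasi-Fuchsian $3$-manifold. We write $\VR(X,Y)$ for its renormalized volume, normalized to vanish on the Fuchsian locus $X=Y$, and $\ell_\gamma(X,Y)$ for the complex length of a curve $\gamma$. If $\gamma$ is simple, the curve operator $C_\gamma$ acts on $\V(S_g)$ by $-2\cos\frac{2\pi(a+1)}{r}$ on the summand where $\gamma$ has color $a$.

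Our main result is the analog of \eqref{eqCY} for these manifolds, with the top Hodge lines as boundary conditions at infinity.

\begin{theorem*}[Volume and lengths, (\ref{thmmain})]
Let $g\geq 2$. There is an open neighborhood of the Fuchsian locus on which, locally uniformly as $r\to\infty$,
\[
 \frac{|\langle\Omega_X,\Omega_Y\rangle|^2}{\langle\Omega_X,\Omega_X\rangle\langle\Omega_Y,\Omega_Y\rangle}
 =\exp\Big(\frac{r}{2\pi}\VR(X,Y)+O(1)\Big),
\]
and, for all essential simple closed curves $\gamma_1,\dotsc,\gamma_k$,
\[
 \frac{\langle C_{\gamma_1}\dotsm C_{\gamma_k}\Omega_X,\Omega_Y\rangle}{\langle\Omega_X,\Omega_Y\rangle}
 =\prod_{i=1}^k2\cosh\frac{\ell_{\gamma_i}(X,Y)}{2}+O\Big(\frac1r\Big).
\]
\end{theorem*}

\begin{corollary*}[Weil--Petersson limit, (\ref{corWP})]
The curvature form of the top Hodge bundle of $\V_g$, divided by $r$, converges to a positive multiple of the Weil--Petersson form. The error is $O(1/r)$ in every $C^k$ norm on compact subsets of $\M_g$.
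\end{corollary*}

We expect the main theorem to hold on the whole quasi-Fuchsian space, but we do not prove this. Nor do we prove \eqref{eqCY} for any closed manifold.

\subsection{Relation to earlier work}

At the unitary root, the large level limit of curve operators is governed by the $\mathrm{SU}(2)$ character variety; see for example \cite{And}. Here the Hodge filtration selects the Fuchsian representation instead.

The idea that the equation of Belavin, Polyakov and Zamolodchikov \cite{BPZ} degenerates to the uniformizing equation goes back to Polyakov. The classical side of this picture is due to Zograf--Takhtajan \cite{ZT}, Takhtajan--Teo \cite{TT} and Krasnov--Schlenker \cite{KS}. In physics, the $(2,r)$ models are expected to be related to hyperbolic surfaces for large $r$ \cite{SSS}. Rigorous classical limits were obtained by Lacoin, Rhodes and Vargas for Liouville theory \cite{LRV}, and by Berman for canonical point processes \cite{Ber}. Both works start from a positive measure. In our setting the positivity comes from the Hodge--Riemann relations.

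We use Godfard's existence theorem as a black box. The Hodge numbers of Proposition \ref{prophodge} are, up to normalization, a special case of those in \cite{God}. We derive them again in order to fix conventions. The description of curve operators by transport of a degenerate field is standard in physics \cite{AGGTV}. The estimates on nested polydisks in Section \ref{secoff} follow the method of the abstract Cauchy--Kovalevskaya theorem \cite{Nir}.

\subsection{Outline of the proof}

We first let a point of color $1$ move on a totally degenerate curve. There the flat bundle is a sum of hypergeometric systems. A degree count shows that its quotient by the top Hodge line has no section of the weight of $\Omega$. By specialization, $\Omega$ lies in the top line. The BPZ equation then says that the square of the Higgs field in the direction of the moving point kills $\Omega$, and the uniformization theorem follows from the Ahlfors--Schwarz lemma.

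For the main theorem we use two points of color $1$. The uniformization theorem gives the size of the pairing on the Fuchsian locus, up to a factor $e^{o(r)}$. A Schwarz lemma bounds the normalized pairing at distance $t$ from this locus by $e^{Crt^2+o(r)}$. On the other hand, the BPZ equation, invariance under the surface group and the Eichler--Shimura isomorphism give a dichotomy: the normalized pairing is either bounded, or grows at least like $e^{\epsilon rt}$. For small $t$ the second case is excluded. We recover closed surfaces by fusing the two points.

\subsection{Organization of the paper}

Section \ref{secblocks} recalls the facts we need on minimal models. Section \ref{sectop} identifies the top Hodge bundle, and Section \ref{seccurv} contains the curvature estimates. The two-point pairing is studied on the Fuchsian locus in Section \ref{secon} and near it in Section \ref{secoff}. The main theorem is proved in Section \ref{secproof}.

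\section{Conformal blocks of the minimal models}\label{secblocks}

\subsection{The modular functor}

Throughout, $r=2m+3$ with $m\geq 1$, and $\hbar=2/r$. The $(2,r)$ minimal model is the simple Virasoro vertex operator algebra of central charge $c=13-3r-12/r$. It is strongly rational. Its simple modules are self-dual, are indexed by the colors $a\in\{0,\dotsc,m\}$, and have lowest weights $h_a=a(a+2-r)/2r$ \cite{BFM,Wan}. Put $a^+=\min(a+1,m)$ and $x=m-a$. Then
\begin{equation}\label{eqweights}
\begin{gathered}
 h_1=-\frac mr,\qquad h_a-h_m=\frac{x(x+1)}{2r},\\
 h_{a^+}-h_a=-\frac xr,\qquad h_{a-1}-h_a=\frac{x+1}{r}.
\end{gathered}
\end{equation}
A triple of colors is \emph{admissible} if its sum is at least $2m$, or if its sum is even and it satisfies the triangle inequalities. The fusion coefficient is $1$ for admissible triples and $0$ otherwise. In particular, $1$ and $a\geq1$ fuse to $a-1$ and $a^+$.

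Let $\V_g(\ua)$ be the sheaf of coinvariants, tensored with $\lambda^{-c/2}\otimes\bigotimes_i\psi_i^{-h_{a_i}}$ so that it is flat. Here $\lambda$ is the determinant of the bundle of abelian differentials and the $\psi_i$ are the cotangent lines. These flat bundles form a modular functor, equivalent to the Reshetikhin--Turaev functor of its modular category \cite{BFM,DGT1,DGT2,DW}. Ribbon categories with the above fusion rules are classified \cite{FK}; see \cite[Lemma 4.2]{NWZ}. The twists $e^{2i\pi h_a}$ identify ours with the $\SO$ category at $A=e^{i\pi/r}$, the color $a$ corresponding to the even element of $\{a,r-2-a\}$.

As in \cite{God}, we regard $\V_g(\ua)$ as a flat bundle on a finite gerbe over the proper orbifold $\oM_{g,n}(r)$, whose local coordinates at the boundary are $r$-th roots of the plumbing parameters. We omit the gerbe from the notation. Degrees are orbifold degrees.

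\begin{theorem}[Godfard \cite{God}]\label{thmgod}
The bundles of a complex modular functor carry polarizable complex variations of Hodge structures, with rational bidegrees, for which the gluing, vacuum and permutation isomorphisms preserve the Hodge decompositions. They are unique up to shifting the bidegrees of $\V_g(\ua)$ by $\sum_i\delta(a_i)$, where $\delta$ is any $\mathbb{Q}^2$-valued function with $\delta(0)=0$.
\end{theorem}

We choose the shift so that each $\V_0(a,a)$ has type $(0,0)$, and call the first index $p$ the \emph{Hodge degree}. We write $E^0$ for the Hodge bundle of maximal degree $p_{\max}$, and $E^j$ for the one of degree $p_{\max}-j$. The bundles $F_j=\bigoplus_{i\leq j}E^i$ are holomorphic, and the connection maps $F_j$ to $F_{j+1}$. The induced maps $\theta:E^j\to E^{j+1}$ form the Higgs field. A polarization $\langle\cdot,\cdot\rangle$ is taken to be positive on $E^0$, and $\|\cdot\|$ is the associated Hodge norm.

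\subsection{The primary vector}

Choose local frames of $\lambda$ and of the $\psi_i$. In a flat frame, $\Omega$ is then a holomorphic vector-valued function, of weight $h_{a_i}$ in the $i$-th point. We use the following three standard properties.

\begin{description}
\item[(Sew)] \cite{DGT2,Gui,DW} Near a stable curve with plumbing parameters $q_e$, let $\bigoplus_\kappa\V_\kappa$ be the flat gluing decomposition, indexed by the colorings $\kappa$ of the nodes. Then
\[
 \Omega=\sum_\kappa\Big(\prod_eq_e^{h_{\kappa(e)}}\Big)\Omega_\kappa ,
\]
where $\Omega_\kappa$ is holomorphic in the $q_e$, has values in $\V_\kappa$, and restricts at $q=0$ to the product of the primary vectors of the components. The primary vector of an admissible triple is non-zero.

\item[(BPZ)] \cite{BPZ,EO,FBZ} Choose holomorphic families of local coordinates around the marked points, and let $z$ be the position of a point of color $1$. The null vector $L_{-1}^2-\hbar L_{-2}$ gives
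\[
 \partial_z^2\Omega=\hbar\Big(D+\beta+\frac{c}{12}R(z)\Big)\Omega .
\]
Here $D$ is a holomorphic vector field and $\beta=\sum_ih_{a_i}\beta_i$, with $D$ and the holomorphic functions $\beta_i$ independent of $r$. The function $R(z)$ is the Schwarzian derivative of a chart of a projective structure on the unmarked curve. This structure is determined by the frame of $\lambda$ and varies holomorphically. When $z$ is forgotten, $D$ projects to the Schiffer variation $s(z)$. We identify cotangent vectors with quadratic differentials $\varphi$ by $\varphi(s(z))=\varphi(z)$. The Beltrami differential of $s(z)$ is $\pm\pi\delta_z$.

\item[(OPE)] When two points $z,w$ of color $1$ collide,
\[
 \Omega(z,w)=(z-w)^{1/r}\,\Phi(z,w)+(z-w)^{1-3/r}\,\Psi(z,w),
\]
where $\Phi$ and $\Psi$ are holomorphic and symmetric, with values in the channels $1^+$ and $0$ respectively. The vector $\Psi(w,w)$ is the primary vector with both points removed. This is (Sew) together with the skew-symmetry of intertwining operators \cite{FHL}.
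\end{description}

\section{The top Hodge bundle}\label{sectop}

\subsection{Hypergeometric systems and Hodge numbers}

\begin{lemma}\label{lemhyper}
Let $W=\V_0(1,a_1,a_2,a_3)$ be non-zero, and view it on the orbifold line described by the first point. Put $x_i=m-a_i$ and $s=x_1+x_2+x_3$.
\begin{description}
\item[(1)] If $s\geq m$, then $W$ is unitary and has a single Hodge degree.
\item[(2)] If $s<m$, then $W=E^0\oplus E^1$ with both summands of rank $1$. The bundle $E^0$ is spanned by $\Omega$ and has degree $(m-s)/r$. Its fiber at the $i$-th puncture is the channel $a_i^+$.
\end{description}
\end{lemma}

\begin{proof}
By the fusion rules, $W$ has rank $2$ if $s<m$ and rank $1$ if $s=m$. In rank $1$ the monodromy is finite and there is nothing to prove. Suppose the rank is $2$. Trivialize the weight of the moving point by the logarithmic cotangent bundle, which has degree $1$. By (Sew) and \eqref{eqweights}, the two components of $\Omega$ at the $i$-th puncture are non-zero, with exponents $-x_i/r$ and $(x_i+1)/r$. They therefore form a fundamental system of solutions of the hypergeometric equation (BPZ). Its exponent differences are $\vartheta_i=(2x_i+1)/r\in(0,1)$.

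If $s>m$, then $\sum\vartheta_i>1$. Since the channels $a_i-1$ all occur, the $a_i$ satisfy the triangle inequalities, which gives $\vartheta_i+\vartheta_j-\vartheta_k<1$. The Schwarz triangle is thus a non-degenerate spherical triangle. Hence $W$ is irreducible and unitary, and its Hodge structure, which is unique up to shift, has a single degree.

If $s<m$, the line subbundle spanned by $\Omega$ has degree $-h_1-\sum x_i/r=(m-s)/r>0$. So $W$ is not unitary and its Higgs field is non-zero. Then $W=E^0\oplus E^1$, and $W/E^0$ has negative degree. It follows that $\Omega$ spans $E^0$. The smaller exponent at each puncture is that of $a_i^+$.
\end{proof}

\begin{proposition}\label{prophodge}
For an admissible triple, the Hodge degree $p$ of $\V_0(a_1,a_2,a_3)$ satisfies
\[
 2p=d(a_1,a_2,a_3):=\max(0,\,a_1+a_2+a_3-2m).
\]
\end{proposition}

\begin{proof}
Let $W$ be as in Lemma \ref{lemhyper}, let $\{i,j,k\}=\{1,2,3\}$, and let $b$ be a channel occurring at the $i$-th puncture. Then
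\[
 d(1,a_i,b)+d(b,a_j,a_k)=
 \begin{cases}
  m-s+1&\text{if }s\leq m\text{ and }b=a_i^+,\\
  m-s-1&\text{if }s<m\text{ and }b=a_i-1,\\
  0&\text{if }s>m.
 \end{cases}
\]
In the last case, note that $a_i=b=m$ is excluded by the triangle inequality. By Lemma \ref{lemhyper} and gluing, $2p$ satisfies the same formula up to a constant depending only on $W$. So if $e=2p-d$, the sum $e(1,a_i,b)+e(b,a_j,a_k)$ does not depend on $i$ or $b$.

We have $e(0,a,a)=0$ by our normalization. Taking $W=\V_0(1,1,a,a)$ gives $e(1,a,b)=0$. For an admissible triple with $a_1\geq1$, taking $W=\V_0(1,a_1-1,a_2,a_3)$ then gives $e(a_1,a_2,a_3)=e(a_1-1,b,a_3)$ for some $b$. We conclude by induction on $a_1$.
\end{proof}

Since $d\equiv a_1+a_2+a_3$ modulo $2$, the Hodge degrees of any $\V_g(\ua)$ differ by integers. They are non-negative.

Call $(g;\ua)$ \emph{good} if $g\geq1$, $2g-2+n>0$ and all $a_i\geq1$. In this case there is a totally degenerate curve $C_0$ with at most one marked point on each component. We fix one.

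\begin{corollary}\label{corline}
If $(g;\ua)$ is good, then $E^0$ has rank $1$ and $2p_{\max}=(2g-2)m+\sum a_i$. The fiber of $E^0$ at $C_0$ is given by coloring all nodes by $m$.
\end{corollary}

\begin{proof}
A component of $C_0$ contributes at most $m$ to $2p$ if it has no marked point, and at most $a_i$ if it carries the $i$-th point. In both cases equality holds exactly when all its nodes have color $m$.
\end{proof}

\subsection{The primary vector spans the top Hodge bundle}

\begin{theorem}\label{thmtop}
Let $g\geq2$ and $n\geq0$. For all colors $\ua$, the bundle $E^0\subset\V_g(\ua)$ has rank $1$, and $\Omega$ spans it at every point of $\M_{g,n}$.
\end{theorem}

\begin{proof}
Points of color $0$ can be removed by the vacuum isomorphism, so the rank is given by Corollary \ref{corline}.

\emph{Step 1: if $(g;\ua)$ is good, the primary vector of $V=\V_g(1,\ua)$ lies in $E^0$.}
Take a disk in $\oM_{g,n}(r)$ through $C_0$, given by $q_e=c_et^r$ with all $c_e\neq0$. Over it the point of color $1$ describes a family of twisted curves, with local equation $w'w''=t$ at the nodes. On this family consider the line bundle
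\[
 N=\omega_{\log}^{\,m/r}\Big(-\sum_i\frac{m-a_i}{r}\,p_i\Big),
\]
where $\omega_{\log}$ is the logarithmic dualizing sheaf and the $p_i$ are the marked points. By (Sew) and \eqref{eqweights}, after multiplication by a power of $t$, the vector $\Omega$ is a holomorphic section of $V\otimes N^{-1}$. Suppose its image in $(V/E^0)\otimes N^{-1}$ is non-zero. Dividing this image by the largest possible power of $t$, we get a non-zero section over $C_0$. We show that there is no such section.

On the normalization of a component $C_v$, the bundle $V$ is a sum of systems $W_{v,\kappa}$ as in Lemma \ref{lemhyper}, indexed by colorings $\kappa$ of the nodes of $C_0$. The degree of $N$ on $C_v$ is $m/r$ or $a_i/r$, and is positive. If some node of $C_v$ has color less than $m$, the lemma shows that $W_{v,\kappa}$ is unitary, or is an extension of line bundles of degrees less than $\deg N$. So $W_{v,\kappa}\otimes N^{-1}$ has no non-zero section. If all nodes of $C_v$ have color $m$, its sections are the multiples of the primary vector. This vector is non-zero at each node, where it lies in the channel with color $m$ on both sides of the moving point.

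Let $\kappa_0$ be the constant coloring $m$. On $C_v$, the bundle $E^0$ is the top Hodge line of $W_{v,\kappa_0}$. So a section of $(V/E^0)\otimes N^{-1}$ has no $\kappa_0$-component. Suppose that its $\kappa$-component on $C_v$ is non-zero. Then all nodes of $C_v$ have color $m$, and by matching values at the nodes, the $\kappa$-component is non-zero on each adjacent component. As $C_0$ is connected, $\kappa=\kappa_0$, a contradiction.

Our disks cover an open subset of $\M_{g,n}$, so $\Omega$ lies in $E^0$ everywhere. We have also seen that $E^0\otimes N^{-1}$ has degree $0$ on $C_0$. Hence on every fiber
\begin{equation}\label{eqdegree}
 \deg E^0=\deg N=\frac{(2g-2)m+\sum a_i}{r}.
\end{equation}

\emph{Step 2: this vector does not vanish.}
On a smooth complete fiber, $\Omega$ is a section of the degree $0$ bundle $E^0\otimes N^{-1}$. So it vanishes identically or nowhere, and its zero divisor is pulled back from $\M_{g,n}$. Suppose that $\Omega=f^k\Omega'$, with $k\geq1$ maximal, near a smooth point of a hypersurface $f=0$ of $\M_{g,n}$. Comparing orders of vanishing in (BPZ) gives $s(z)f=0$ on this hypersurface for all $z$. Then $df=0$, which is absurd.

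By (Sew), the value of this section at $p_1$ is a multiple of the primary vector of $\V_g(a_1^+,a_2,\dotsc,a_n)$. That vector is therefore also non-zero and spans its top Hodge line. This proves the theorem for $n\geq1$. It also proves the statement for $g=1$ and $n\geq1$ when all colors are $m$.

\emph{Step 3: the primary vector $\Omega_g$ of $\V_g$ lies in $E^0$.}
In $\V_g(1,1)$, Griffiths transversality shows that
\[
 (z-w)^{3/r-1}\big((z-w)\partial_z-\tfrac1r\big)\Omega(z,w)
\]
lies in $F_1$. By (OPE) it tends to $(1-4/r)\Omega_g$ as $z\to w$. The bundle $F_1$ extends continuously to the boundary. By Corollary \ref{corline}, its intersection with the channel $\V_g$ is the top Hodge line of $\V_g$.

\emph{Step 4: $\Omega_g$ does not vanish.}
By (Sew), $\prod_eq_e^{-h_m}\Omega_g$ extends holomorphically to the boundary. Its value there is the product of the primary vectors of the components, with color $m$ at all nodes. Let $Z$ be its zero divisor. It misses the totally degenerate curves, so it contains no boundary stratum. By Step 2 it misses the curves with exactly one node. The intersection of $Z$ with the boundary has pure codimension $2$, so it is empty. Thus $Z$ is a complete hypersurface of $\M_g$, and is empty by \cite{Dia}.
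\end{proof}

The Hermitian form of the modular functor \cite{BHMV}, which defines the correlation functions of the minimal model, is flat and non-degenerate, and the gluing decompositions are orthogonal for it.

\begin{corollary}\label{cornonvanishing}
Let $g\geq2$. On $E^0$ this form is a non-zero constant multiple of any polarization. In particular, its value on $\Omega$ vanishes nowhere on $\M_{g,n}$.
\end{corollary}

\begin{proof}
Write the form as $\langle J\cdot,\cdot\rangle$, with $J$ a flat automorphism. At a totally degenerate curve the Hodge summands are orthogonal for both forms, so $J$ has type $(0,0)$ there. The Hodge components of a flat section over a compact base are flat \cite{Sim}, so $J$ has type $(0,0)$ everywhere. It acts on the line bundle $E^0$ by a holomorphic function, hence by a non-zero constant.
\end{proof}

By analytic continuation, the two forms also give the same pairing $\langle\Omega_X,\Omega_Y\rangle$ up to a constant. The same holds for $\langle v,\Omega_Y\rangle$ with $v$ arbitrary, since $J$ is self-adjoint. From now on we work with polarizations.

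\section{Curvature estimates}\label{seccurv}

On a Riemann surface with coordinate $z$, we write $\ddb$ for $\partial_z\partial_{\bar z}$ and $\theta$ for $\theta(\partial_z)$. For a non-vanishing holomorphic section $\sigma$ of $E^j$, Griffiths' curvature formula gives
\begin{equation}\label{eqcurv}
 \ddb\log\|\sigma\|^2\geq\frac{\|\theta^*\sigma\|^2-\|\theta\sigma\|^2}{\|\sigma\|^2},
\end{equation}
with equality where the Chern derivative of $\sigma$ is proportional to $\sigma$.

\subsection{Uniformization}

We will use the following form of the Ahlfors--Schwarz lemma twice. Let $\rho|dz|^2$ be a metric on a compact Riemann surface minus a finite set, and let $f$ be a smooth function there which is bounded above. Then, for a constant $k>0$,
\begin{equation}\label{eqahlfors}
 \ddb f\geq2\rho\,(e^f-k)\quad\Longrightarrow\quad e^f\leq k .
\end{equation}
Indeed, $\max(f-\log k,0)$ is bounded and subharmonic, hence constant, and the inequality forces this constant to be $0$.

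\begin{theorem}\label{thmunif}
Let $C$ be a smooth curve of genus $g\geq2$ with marked points of colors $a_1,\dotsc,a_n\geq1$. The period metric of $\V_g(1,\ua)$ on $C$ satisfies
\[
 ds_r^2\leq ds^2_{\mathrm{hyp}}\quad\text{and}\quad
 \mathrm{Area}(ds^2_{\mathrm{hyp}})-\mathrm{Area}(ds_r^2)=\frac{4\pi(3g-3+n)}{r}.
\]
\end{theorem}

\begin{proof}
We have $ds_r^2=4\alpha|dz|^2$, where
\[
 \alpha=\|\theta\Omega\|^2/\|\Omega\|^2=-\ddb\log\|\Omega\|^2 .
\]
By (BPZ), $\partial_z^2\Omega$ lies in $F_1$, so $\theta^2\Omega=0$. Since $E^0$ is a line, $\theta^*\theta\Omega=\alpha\Omega$. Applying \eqref{eqcurv} to $\theta\Omega$ gives
\begin{equation}\label{eqliouville}
 \ddb\log\alpha\geq2\alpha
\end{equation}
away from the zeros of $\alpha$, which are finite in number.

At $p_i$ the two exponents of $\Omega$ differ by $\vartheta_i=1-(2a_i+2)/r<1$, and the Hodge norm is continuous in a flat frame. So $\alpha=O(|z-p_i|^{2\vartheta_i-2})$. Write $ds^2_{\mathrm{hyp}}=4\rho|dz|^2$. Then $\ddb\log\rho=2\rho$, and $\rho$ is comparable to $|z-p_i|^{2\vartheta_i-2}$ near $p_i$ \cite{Tro}. Now \eqref{eqahlfors}, with $f=\log(\alpha/\rho)$ and $k=1$, gives $\alpha\leq\rho$.

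The area of $ds_r^2$ is $4\pi\deg E^0$, and that of $ds^2_{\mathrm{hyp}}$ is $2\pi\big(2g-2+\sum(1-\vartheta_i)\big)$. The difference is computed by \eqref{eqdegree}.
\end{proof}

\subsection{Growth under parallel transport}

The rank of $\V_g(\ua)$ grows with $r$, so we need bounds in operator norm.

\begin{lemma}\label{lemschwarz}
Let $E^0\oplus\dots\oplus E^l$ be a polarized variation of Hodge structures on the unit disk, and let $\rho=(1-|z|^2)^{-2}$. The squared operator norm $\nu_j$ of $\theta:E^j\to E^{j+1}$ satisfies $\nu_j\leq(j+1)(l-j)\rho$.
\end{lemma}

\begin{proof}
By shrinking the disk slightly, we may assume that $\nu_j/\rho$ attains its supremum $M_j$. Suppose $M_j>0$. At a maximum point, choose a local holomorphic section $\sigma$ of $E^j$ with vanishing Chern derivative, whose value realizes the norm of $\theta$. The function $\|\theta\sigma\|^2/(\rho\|\sigma\|^2)$ has a local maximum there. Applying \eqref{eqcurv} to $\theta\sigma$, and its equality case to $\sigma$, gives $2\rho\geq2\nu_j-\nu_{j-1}-\nu_{j+1}$ at this point. Hence
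\[
 2M_j-M_{j-1}-M_{j+1}\leq2,\qquad M_{-1}=M_l=0,
\]
and the inequality is trivial if $M_j=0$. The sequence $(j+1)(l-j)$ solves the corresponding equalities, so it dominates $M_j$ by convexity.
\end{proof}

From now on $g\geq2$ is fixed, and the letter $C$ denotes constants independent of $r$.

\begin{corollary}\label{cortransport}
Let $x,y$ be points at distance at most $t$ in a fixed relatively compact coordinate ball of $\M_{g,2}$. Then, in $\V_g(1,1)$,
\[
 |\langle\Omega(x),\Omega(y)\rangle|\leq e^{Crt^2}\,\|\Omega(x)\|_x\|\Omega(y)\|_y .
\]
\end{corollary}

\begin{proof}
By Corollary \ref{corline}, $l\leq(g-1)m+1$. So $\theta$ has norm at most $C\sqrt{r(j+1)}$ on $E^j$, in any unit direction. Transport a unit vector of $E^0_x$ along the segment to $y$, parametrized by $[0,1]$. The flat connection is the sum of $\theta+\theta^*$ and of a unitary connection preserving the grading. So the norms $v_j$ of the Hodge components satisfy
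\[
 v_j'\leq\tau\big(\sqrt j\,v_{j-1}+\sqrt{j+1}\,v_{j+1}\big),\qquad\tau=Ct\sqrt r .
\]
The corresponding system of equalities has non-negative coefficients, and its solution at time $1$ is $e^{\tau^2/2}\tau^j/\sqrt{j!}$. Hence $\sum_jv_j(1)^2\leq e^{2\tau^2}$. Finally, the polarization is bounded by the Hodge norm at $y$.
\end{proof}

\section{The two-point pairing on the Fuchsian locus}\label{secon}

\subsection{Quasi-Fuchsian coordinates}

For $p=(X,Y)\in\T\times\overline\T$, let $\Gamma_p$ be the quasi-Fuchsian group whose two domains of discontinuity $D_p^+$ and $D_p^-$ uniformize $X$ and $\overline Y$. It depends holomorphically on $p$. We normalize it so that exchanging $X$ and $Y$ conjugates it by $z\mapsto\bar z$, and so that $D^+_{(X,X)}$ is the upper half-plane. Fix a holomorphic frame of $\lambda$ on $\T$.

For $z,w\in D_p^+$ and $z',w'\in D_p^-$, put $y=(z,w,z',w')$ and
\[
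 F(p,y)=\big\langle\Omega(X;z,w),\,\Omega(Y;\bar z',\bar w')\big\rangle ,
\]
where the pairing is in $\V_g(1,1)$ and the frames of the $\psi_i$ are given by these coordinates. This function is holomorphic. Its domain has as fiber over $p$ the product of the universal covers of the two configuration spaces of pairs of points.

Fix $p_0=(X_0,X_0)$ and $y_0=(z_0,w_0,\bar z_0,\bar w_0)$. Near $(p_0,y_0)$, the \emph{real locus} is defined by $X=Y$, $z'=\bar z$, $w'=\bar w$. We choose the branch of $F$ so that it restricts there to $Z=\|\Omega\|^2$.

In these coordinates, the term $R$ of (BPZ) is a quadratic differential $\varphi_p^+(z)$ on $X$. The second argument of the pairing gives in the same way a quadratic differential $\varphi_p^-(z')$ on $\overline Y$. Together they define a holomorphic $1$-form $\varphi$ on $\T\times\overline\T$. For each variable $v\in\{z,w,z',w'\}$ we have
\begin{equation}\label{eqBPZF}
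 \partial_v^2F=\hbar\Big(D_v+\beta_v+\frac c{12}\varphi(s(v))\Big)F .
\end{equation}
Here $D_v$ is a holomorphic vector field in $(p,y)$ which is independent of $r$ and projects to the Schiffer variation $s(v)$ of $X$ or $\overline Y$. The function $\beta_v$ is holomorphic and locally bounded uniformly in $r$.

\subsection{The classical limit}

\begin{lemma}\label{lemfiber}
On the real locus near $(p_0,y_0)$, we have $\log Z(X,z,w)=\log Z(X,z_0,w_0)+O(1)$. Moreover $\partial_z^2Z/Z\to0$ in $L^2$ of a disk around $z_0$, uniformly in $X$ and $w$.
\end{lemma}

\begin{proof}
Fix $X$ and $w$, and let $z$ vary on the compact surface $X$. Put $\chi=2g-2$ and $\rho=(2\,\mathrm{Im}\,z)^{-2}$. Let $G$ be the Green function with $\ddb G=\pi\delta_w-2\rho/\chi$ and $\max G=0$, so that $G-\log|z-w|^2$ is bounded near $w$.

Let $\alpha$ be as in the proof of Theorem \ref{thmunif}. Near $w$ we have $\alpha=O(|z-w|^{-8/r})$, so $f=\log(\alpha/\rho)+4G/r$ is bounded above. By \eqref{eqliouville} it satisfies the hypothesis of \eqref{eqahlfors} with $k=1+4/(r\chi)$. Therefore
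\[
 \alpha\leq\Big(1+\frac4{r\chi}\Big)e^{-4G/r}\rho .
\]
So the positive part of $\alpha-\rho$ tends to $0$ in $L^2$. By \eqref{eqdegree}, $\int(\alpha-\rho)\to0$. The negative part is bounded by $\rho$, and hence $\alpha\to\rho$ in $L^2$.

The expression $U=\log Z-h_1\log\rho-G/r$ is a single-valued function on $X$. It is bounded near $w$ by (OPE), and
\[
 \ddb U=-\alpha-2h_1\rho+\frac{2\rho}{r\chi}\longrightarrow0\quad\text{in }L^2 .
\]
So $U$ minus its mean tends to $0$ in $W^{2,2}$, and thus in $C^0$ and $W^{1,4}$. Near $z_0$, this says that $\log Z$ converges in these norms to $\log\mathrm{Im}\,z$, up to a constant. Since $\partial_z^2(\mathrm{Im}\,z)=0$, the second claim follows. All estimates are uniform in $X$ and $w$, and the first claim follows by using them in $z$ and then in $w$.
\end{proof}

\begin{lemma}\label{lemaction}
We have $\varphi=dS$ for a holomorphic function $S$ on $\T\times\overline\T$ which is real on the Fuchsian locus. There are constants $k_r$ such that, uniformly on the real locus near $(p_0,y_0)$,
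\[
 \log Z=-\frac c{12}S(X,X)+k_r+o(r).
\]
\end{lemma}

\begin{proof}
Put $Z_0(X)=Z(X,z_0,w_0)$ and $f=\hbar\log(Z/Z_0)$. Then $f=O(\hbar)$ by Lemma \ref{lemfiber}. We may replace $(z_0,w_0)$ in the definition of $Z_0$ by a holomorphic section of $\M_{g,2}\to\M_g$ through it. The Laplacian of $f$ in holomorphic coordinates on $\M_{g,2}$ is then $O(1)$, by Lemma \ref{lemschwarz} with $j=0$. The interior gradient estimate gives $df=O(\sqrt\hbar)$.

The real locus is maximally totally real, so $D_z$ restricts to a complex vector field on it. Dividing \eqref{eqBPZF} by $Z$, we get
\[
 \frac{\partial_z^2Z}{Z}=\hbar\Big(\partial\log Z_0+\frac c{12}\varphi\Big)(s(z))+O(\sqrt\hbar).
\]
The left side tends to $0$ in $L^2$. The main term on the right is a holomorphic quadratic differential on $X$, and these form a space of fixed finite dimension. So it tends to $0$ uniformly. Adding the complex conjugate, we find that $-\frac{12}{c}\,d\log Z_0$ converges uniformly to the restriction of $\varphi$ to the Fuchsian locus. This restriction is therefore real and closed, and $\varphi$ is closed by analytic continuation. Integration gives the result.
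\end{proof}

The existence of $S$ is also known from \cite{TT}. We define the \emph{normalized pairing} $H$ to be the constant multiple of $e^{cS/12}F$ with $H(p_0,y_0)=1$. Equation \eqref{eqBPZF} becomes
\begin{equation}\label{eqBPZH}
 \partial_v^2H=\hbar\,(D_v+\beta_v)H,\qquad v\in\{z,w,z',w'\}.
\end{equation}
Consider the function
\begin{equation}\label{eqdiastasis}
 \Delta(X,Y)=2\,\mathrm{Re}\,S(X,Y)-S(X,X)-S(Y,Y).
\end{equation}
It is symmetric and vanishes for $X=Y$, so it vanishes to second order there. Corollary \ref{cortransport} and Lemma \ref{lemaction} now give, on the polydisk of small radius $t$ around $(p_0,y_0)$,
\begin{equation}\label{eqapriori}
 |H|\leq\exp\big(Crt^2+o(r)\big).
\end{equation}

\section{The two-point pairing near the Fuchsian locus}\label{secoff}

Let $B_t$ be the polydisk of radius $t$ around $p_0$ in coordinates $p_i$, and let $|\cdot|_t$ be the supremum norm on $B_t$. The aim of this section is to prove the following.

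\begin{proposition}\label{propWKB}
There are $\delta>0$ and, for $r$ large, holomorphic functions $f_r$ on $B_\delta$ with $C^{-1}\leq|f_r|\leq C$, such that
\[
 H(p,y)=f_r(p)\,(z-z')(w-w')+O(\hbar)
\]
uniformly on compact subsets of the domain of $H$ over $B_\delta$.
\end{proposition}

\subsection{The BPZ equations as an evolution equation}

Let $\mathcal S$ be the $16$-dimensional space of polynomials of degree at most $1$ in each of four variables $\bz,\bw,\bz',\bw'$. Let $T(p,y)\in\mathcal S$ be the polynomial that has the same derivatives $\partial^\epsilon$, $\epsilon\in\{0,1\}^4$, as $H(p,\cdot)$ at $y$.

The derivative $\partial_zT$ is $\bz-z$ times the analogous Taylor polynomial of $\partial_z^2H$ in the other three variables. Differentiating \eqref{eqBPZH} in those variables produces further second derivatives. Each comes with a factor $\hbar$ and with fewer additional derivatives, so they can be eliminated inductively by \eqref{eqBPZH}. We obtain a closed system
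\begin{equation}\label{eqsystem}
 d_yT=\hbar\Big(\sum_iA_i\,\partial_{p_i}+B\Big)T .
\end{equation}
The $A_i$ and $B$ are holomorphic $1$-forms with values in $\mathrm{End}(\mathcal S)$, locally bounded uniformly in $r$. If $s(v)=\sum_is_i(v)\partial_{p_i}$, then
\begin{equation}\label{eqleading}
 A_iQ=\sum_v s_i(v)\,(\mathbf v-v)\,Q|_{\mathbf v=v}\;dv+O(\hbar).
\end{equation}

Put $P(p)=T(p,y_0)$.

\begin{lemma}\label{lemdyson}
Consider paths from $y_0$ to $y$, of bounded length, in a compact set contained in the domain for all $p\in\overline{B_{t_0}}$. For $K$ large, $K\hbar\leq1$ and $t+K\hbar\leq t_0$,
\[
 \Big|\,T(\cdot,y)-P-\sum_i\Big(\int_{y_0}^yA_i\Big)\hbar\,\partial_{p_i}P\,\Big|_t
 \leq C\Big(\hbar\,|P|_{t+K\hbar}+\frac1K\,|\hbar\,d_pP|_{t+K\hbar}\Big),
\]
where $C$ does not depend on $K$, $t$ or $r$.
\end{lemma}

\begin{proof}
Expand the solution of \eqref{eqsystem} in iterated integrals. In the $k$-th term, the innermost operator gives a function bounded by $C(\hbar|P|+|\hbar\,d_pP|)$ on $B_{t+K\hbar}$. Estimate each of the other $k-1$ operators by Cauchy's inequality, with a loss of radius $K\hbar/k$. Each contributes a factor $Ck/K$. The simplex of integration has volume at most $C^k/k!$. So for $K$ large the terms with $k\geq2$ contribute a total factor $O(1/K)$. The same estimate shows that the remainder after $k$ iterations tends to $0$.
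\end{proof}

\subsection{Invariance under the surface group}

The group $\mathrm{PSL}_2(\C)^2$ acts on $\mathcal S$ with weight $-1/2$ in each variable, the first factor acting on $(\bz,\bz')$ and the second on $(\bw,\bw')$. The invariants are the multiples of
\[
 I=(\bz-\bz')(\bw-\bw').
\]
Write $P=fI+P_0$, with $P_0$ in the invariant complement, and set
\[
 \xi=(\hbar\,df,\,P_0).
\]

\begin{lemma}\label{lemelliptic}
There are $K$, $C_1$ and $t_0>0$ such that, for $r$ large and $t'=t+2K\hbar\leq t_0$,
\[
 |\xi|_t\leq C_1\hbar\,|f|_t+\tfrac18\,|\xi|_{t'} .
\]
\end{lemma}

\begin{proof}
Let $\gamma$ belong to a finite generating set of $\pi_1(S_g)$. Choose a path from $z_0$ to $\gamma z_0$ which avoids the orbit of $w_0$, and the conjugate path for $z'$. Pushing the first point along $\gamma$ acts on both arguments of the pairing by the same isometry. So $H$ is invariant, with weight $h_1$, under $(z,z')\mapsto(\gamma z,\gamma z')$. Taylor polynomials are equivariant for the weight $-1/2$, and $h_1=-1/2+O(\hbar)$. Therefore
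\[
 T(p,\gamma y_0)=\gamma P+O(\hbar|P|),
\]
where $\gamma$ acts through $\Gamma_p$ and the first factor of $\mathrm{PSL}_2(\C)^2$.

We compare this with Lemma \ref{lemdyson}. That lemma holds uniformly for all endpoints near the endpoint at $p_0$, so we may evaluate it at the endpoint $\gamma y_0$, which depends on $p$. Cauchy's inequality gives $|\hbar\,dP_0|_{t+K\hbar}\leq C|P_0|_{t'}/K$. Using \eqref{eqleading}, we get
\begin{equation}\label{eqcocycle}
 \big|(\gamma-1)P_0-(\bw-\bw')\,e_\gamma(\hbar\,df)\big|_t
 \leq C\Big(\hbar|f|_{t'}+\frac1K|\xi|_{t'}\Big).
\end{equation}
Here, for a covector $u$ given by quadratic differentials $u^+$ on $X$ and $u^-$ on $\overline Y$,
\[
 e_\gamma(u)=\int_{\bar z_0}^{\gamma\bar z_0}(\bz-\zeta)(\bz'-\zeta)\,u^-(\zeta)\,d\zeta
 -\int_{z_0}^{\gamma z_0}(\bz-\zeta)(\bz'-\zeta)\,u^+(\zeta)\,d\zeta .
\]
There is a similar inequality for the second point.

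The expressions on the left of these inequalities depend linearly on $\xi=(u,P_0)$. We claim that this linear map is injective at $p_0$. Suppose that they all vanish. The map $\gamma\mapsto e_\gamma(u)$ is the Eichler cocycle of $(-u^+,u^-)$, with values in $\mathrm{Sym}^2\C^2$. Projecting onto the summand $\mathrm{Sym}^2\C^2\otimes\C(\bw-\bw')$ of $\mathcal S$ shows that it is a coboundary. So $u=0$ by the Eichler--Shimura isomorphism \cite[Chapter 8]{Shi}. Then $P_0$ is invariant under the Zariski dense subgroup $\Gamma_{p_0}\times\Gamma_{p_0}$, and hence $P_0=0$.

By continuity the map is uniformly injective on $B_{t_0}$ for small $t_0$. So $|\xi|_t$ is bounded by a constant times the right side of \eqref{eqcocycle}. Integrating $df$ gives
\begin{equation}\label{eqstep}
 |f|_{t'}\leq|f|_t+CK|\xi|_{t'} .
\end{equation}
Thus $|\xi|_t\leq C\hbar|f|_t+C(K^{-1}+K\hbar)|\xi|_{t'}$. We choose $K$ large, and then $r$ large.
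\end{proof}

\subsection{Proof of Proposition \ref{propWKB}}

We claim that, for $\delta$ small and $r$ large,
\begin{equation}\label{eqclaim}
 |\xi|_t\leq2C_1\hbar\,|f|_t\qquad\text{for all }t\leq\delta .
\end{equation}
Suppose that this fails at some $t$. Lemma \ref{lemelliptic} gives $|\xi|_{t'}\geq4|\xi|_t$. By \eqref{eqstep},
\[
 2C_1\hbar|f|_{t'}\leq|\xi|_t+CK\hbar\,|\xi|_{t'}<|\xi|_{t'} ,
\]
so the inequality fails at $t'$ as well. Since $H(p_0,y_0)=1$, we have $|f|_t+|\xi|_t\geq C^{-1}$, and so $|\xi|_t\geq C^{-1}\hbar$. Iterating up to the radius $2\delta$, we find
\[
 |\xi|_{2\delta}\geq C^{-1}\hbar\cdot4^{\delta r/4K}.
\]
On the other hand, \eqref{eqapriori} and Cauchy's inequality give $|\xi|_{2\delta}\leq\exp(Cr\delta^2+o(r))$. For $\delta$ small and $r$ large these bounds are incompatible. This proves \eqref{eqclaim}.

In particular $|df|_t\leq2C_1|f|_t$. After decreasing $\delta$, it follows that $|f-f(p_0)|\leq\frac12|f(p_0)|$ on $B_\delta$. Also $P_0=O(\hbar|f(p_0)|)$, so the normalization of $H$ bounds $|f(p_0)|$ above and below. Hence $P=fI+O(\hbar)$, and $d_pP=O(1)$ on compact subsets of $B_\delta$.

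Finally, the proof of Lemma \ref{lemdyson} applies on a small polydisk around any point of $B_\delta$, and to any compact set of paths in the fiber over that point. It gives $T=fI+O(\hbar)$. Evaluating this polynomial at $y$ proves the proposition, with $f_r=f$. \qed

\section{Proof of the volume formula}\label{secproof}

We recall two properties of the renormalized volume \cite{TT,KS,BBB}. Let $\Sigma$ be the Schwarzian derivative of the Riemann map of $D_p^+$, viewed as a quadratic differential on $X$. Up to a sign depending on conventions, the derivative of $\VR$ in the direction of a Beltrami differential $\mu$ on $X$ is $\mathrm{Re}\int_X\mu\,\Sigma\,dx\,dy$. Moreover, $\VR(\cdot,Y)$ is a potential for a positive multiple of the Weil--Petersson form.

\begin{theorem}\label{thmmain}
Let $g\geq2$. There is an open neighborhood of the Fuchsian locus in $\T\times\overline\T$ on which the following hold, locally uniformly as $r\to\infty$.
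\begin{description}
\item[(1)] We have
\[
 \frac{|\langle\Omega_X,\Omega_Y\rangle|^2}{\langle\Omega_X,\Omega_X\rangle\langle\Omega_Y,\Omega_Y\rangle}
 =\exp\Big(\frac{r}{2\pi}\VR(X,Y)+O(1)\Big).
\]
\item[(2)] For all essential simple closed curves $\gamma_1,\dotsc,\gamma_k$,
\[
 \frac{\langle C_{\gamma_1}\dotsm C_{\gamma_k}\Omega_X,\Omega_Y\rangle}{\langle\Omega_X,\Omega_Y\rangle}
 =\prod_{i=1}^k2\cosh\frac{\ell_{\gamma_i}(X,Y)}{2}+O\Big(\frac1r\Big).
\]
\end{description}
\end{theorem}

Since $X_0$ was arbitrary, it is enough to work on the polydisk $B_\delta$ of Proposition \ref{propWKB}. We identify $\V_g$ with the channel $0$ of $\V_g(1,1)$ at a collision of the two points. Up to sign, the polarization of $\V_g(1,1)$ restricts to a polarization of $\V_g$.

\subsection{Fusing the two points}

Put $(z,w)=(\zeta+\tau,\zeta-\tau)$, with $\zeta$ fixed and $\tau$ on a small circle, and write $\Omega(\tau)$ for the primary vector. The functions $\Phi$ and $\Psi$ of (OPE) are even in $\tau$. Therefore
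\[
 \Psi(\zeta+\tau,\zeta-\tau)=
 \frac{\Omega(e^{i\pi}\tau)-e^{i\pi/r}\,\Omega(\tau)}{\big(e^{i\pi(1-3/r)}-e^{i\pi/r}\big)(2\tau)^{1-3/r}} .
\]
The mean of the left side over the circle is $\Omega_X$. Thus $\Omega_X=\int\Omega\,d\mu_r$, where the $\mu_r$ are complex measures supported in a fixed compact subset of the universal cover of the configuration space. They satisfy $\mu_r=\mu+O(\hbar)$ in total variation. On a polynomial of degree at most $1$ in each of $z$ and $w$, the limit $\mu$ gives the coefficient of $z-w$ in the antisymmetric part. In particular $(\mu\otimes\bar\mu)(I)=1/2$. Proposition \ref{propWKB} gives
\begin{equation}\label{eqclosed}
 \langle\Omega_X,\Omega_Y\rangle=k_r'\,e^{-cS(X,Y)/12}\,\Big(\tfrac12f_r(X,Y)+O(\hbar)\Big),
\end{equation}
where $k'_r$ is a non-zero constant. The last factor is holomorphic, and its modulus is bounded above and below.

\begin{proof}[Proof of Theorem \ref{thmmain}(1)]
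By \eqref{eqclosed}, the logarithm of the left side is $-\frac c{12}\Delta+O(1)$, with $\Delta$ as in \eqref{eqdiastasis}. All derivatives of the error are $O(1)$, by Cauchy's inequality.

The $(1,0)$-derivative of $\Delta$ in $X$ is $\varphi^+_{(X,Y)}-\varphi^+_{(X,X)}$. By the chain rule for Schwarzian derivatives, this is $\Sigma$. Since $s(z)$ has Beltrami differential $\pm\pi\delta_z$, the $(1,0)$-derivative of $\VR$ in $X$ is $\pm\frac\pi2\Sigma$. Both functions are real and vanish for $X=Y$, so $\Delta=\pm\frac2\pi\VR$.

The top Hodge bundle has non-negative curvature and $c\to-\infty$. So \eqref{eqclosed} shows that $\Delta$ is plurisubharmonic in $X$, and the sign is $+$. Finally, $-\frac{c}{12}\cdot\frac2\pi=\frac r{2\pi}+O(1)$.
\end{proof}

Taking $\ddb$ in $X$, and using the bound on the derivatives of the error, we obtain the following.

\begin{corollary}\label{corWP}
The first Chern form of $E^0\subset\V_g$ for the Hodge metric is
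\[
 \frac{r}{4\pi^2}\,i\ddb\,\VR(\cdot,Y)+O(1)
\]
in every $C^k$ norm on compact subsets of $\M_g$. After division by $r$, it converges to a positive multiple of the Weil--Petersson form.
\end{corollary}

\subsection{Curve operators}

\begin{proof}[Proof of Theorem \ref{thmmain}(2)]
The group of framed braids on two strands in $S_g$ acts on $\V_g(1,1)$. We first express $C_\gamma$ in its group algebra.

Let $\sigma$ be the half-turn which exchanges the two nearby points and keeps their framings parallel. Its eigenvalues are $e^{i\pi/r}$ and $e^{i\pi(1-3/r)}$. So the projector onto $\V_g$ is
\[
 \Pi=\frac{\sigma-e^{i\pi/r}}{e^{i\pi(1-3/r)}-e^{i\pi/r}} .
\]
Represent $\gamma$ by a simple curve through the first point, with the second point just to one side. Let $M_\gamma$ push the first point around $\gamma$, keeping a constant angle between its framing and the curve. This is the quotient of the Dehn twists along the two parallels of $\gamma$ on either side of the first point. If these have colors $a$ and $b$, it acts by $e^{\pm2i\pi(h_b-h_a)}$.

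Let $d_a=(-1)^a\sin\frac{2\pi(a+1)}r\big/\sin\frac{2\pi}r$ be the quantum dimensions. In $\V_0(a,1,1,a)$, the projector $\Pi_b$ onto the channel $b$ between the two points satisfies $\Pi\,\Pi_b\,\Pi=\frac{d_b}{d_1d_a}\Pi$. The formula for the Hopf link \cite[Section 3.1]{BK} gives
\[
 \sum_b\frac{d_b}{d_1d_a}e^{\pm2i\pi(h_b-h_a)}
 =\frac{e^{\pm2i\pi h_1}}{d_1}\Big(-2\cos\frac{2\pi(a+1)}r\Big).
\]
Hence, on $\V_g$,
\begin{equation}\label{eqloop}
 C_\gamma=e^{\mp2i\pi h_1}d_1\,\Pi M_\gamma\Pi=\big(2+O(\hbar)\big)\,\Pi M_\gamma\Pi .
\end{equation}

It follows that $C_{\gamma_1}\dotsm C_{\gamma_k}$ is a linear combination of finitely many fixed braids, with coefficients that converge at the rate $O(\hbar)$. A braid maps $\int\Omega\,d\mu_r$ to the integral of $\Omega$ against the translated measure, multiplied by an automorphy factor of weight $h_1=-1/2+O(\hbar)$. We may therefore apply Proposition \ref{propWKB} as in the proof of \eqref{eqclosed}. Up to $O(\hbar)$, the quotient in (2) is computed by letting the braids act on $\mu$, regarded as a linear form on the polynomials of degree at most $1$ in each of $z$ and $w$.

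These linear forms make up the space $\C^2\otimes\C^2$. There $\sigma$ acts by the flip, so $\Pi$ becomes the projector onto the antisymmetric line $\C\mu$. The braid $M_\gamma$ acts by $\tilde\gamma\otimes1$, where $\tilde\gamma\in\mathrm{SL}_2(\C)$ is a lift of the holonomy of $\gamma$ in $\Gamma_p$. Thus $2\,\Pi M_\gamma\Pi$ becomes $\mathrm{tr}(\tilde\gamma)\,\Pi$.

It remains to determine the lift, which can be done at a Fuchsian point. In a coordinate $u$ in which $\gamma$ is the translation by $\ell_\gamma$, the framing is constant. The affine functions of weight $-1/2$ are spanned by $e^{\pm u/2}$. So $\mathrm{tr}(\tilde\gamma)=2\cosh(\ell_\gamma/2)$, and \eqref{eqloop} gives the result.
\end{proof}

\end{document}
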